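\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\capof}{\operatorname{cap}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\en}{\operatorname{en}}
\newcommand{\pp}[1]{\par\medskip\noindent\textbf{\emph{#1}}\enspace}

\title{Stabbing Segments by a Short Tour Is Hard to\\
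Approximate within Any Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the traveling salesman problem with neighborhoods, which asks
for a shortest closed curve stabbing a given family of planar regions.
We prove that it is NP-hard to approximate within any constant factor
when the regions are line segments, even if all slopes are arbitrarily
close to zero.  For segments, only APX-hardness was known.  The same
hardness holds for similar copies of any fixed convex polygon, although
disks admit a constant-factor approximation.

We start from the Unique Games theorem and place the segments just above
a terrain, which they leave at \(K\) very different angles.  The
segments with any one angle can be stabbed at constant cost, so the
difficulty lies in sharing one tour among all angles.  On NO instances,
an averaging argument over scales forces length \(\Omega(\log K)\).  On
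YES instances, the two ends of each segment play a hat-guessing game,
and a winning strategy gives a tour whose length is an arbitrarily small
multiple of \(\log K\).
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Let \(S\) be a family of \(n\) connected regions in the plane.  A curve
\emph{stabs} a region if the two have a common point.  The
\emph{traveling salesman problem with neighborhoods} (TSPN), introduced
by Arkin and Hassin~\cite{AH94}, asks for a shortest closed curve, or
\emph{tour}, stabbing all of \(S\).  When the regions are points, the
problem has a polynomial-time approximation
scheme~\cite{Arora98,Mitchell99}.  Line segments are the next simplest
regions.

Mata and Mitchell~\cite{MM95} gave an \(O(\log n)\)-approximation for
connected regions in 1995.  Constant factors are known for regions of
comparable diameter~\cite{DM03}, for pairwise disjoint
regions~\cite{Mitchell10}, and for arbitrary disks~\cite{DTdisks}.
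Parallel segments of similar length admit an approximation
scheme~\cite{GS25}.  Dumitrescu and T\'oth~\cite[Section~6]{DTlines}
asked whether a constant factor is possible for all planar convex
bodies.

The published lower bounds leave room for such an algorithm.  De Berg et
al.~\cite{BGK05} proved APX-hardness for general regions, and
Elbassioni, Fishkin, and Sitters~\cite{EFS09} proved it for segments.
Safra and Schwartz~\cite{SS06} excluded every constant factor for
disconnected regions, but for connected planar regions their bound is
\(2-\eps\).  We show that no constant factor is possible already for
segments.

Our starting point is the work of Elbassioni, Gajjala, and
Ray~\cite{EGR26} on stabbing by lines.  They combine the Unique Games
theorem of OpenAI~\cite{UGT} with the framework of Kumar, Manokaran,
Tulsiani, and Vishnoi (KMTV)~\cite{KMTV11}.  Among their results are the
threshold \(e/(e-1)\) for stabbing horizontal segments by axis-parallel
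lines, and hardness within every constant for stabbing boxes in
\(\R^3\) by supplied candidate lines.  In both reductions an object can
be stabbed in either of two distant places, as can each of our segments.
Their constructions give every variable a private block of candidates.
A tour has no candidate set, may stab a segment anywhere along its
length, and pays for connecting its pieces.  We therefore use their
transfer theorem only to obtain a family of hard digraphs, and create
the gap by a different mechanism.

\paragraph*{Results.}
All input coordinates are rational.  The results rest on the Unique
Games theorem through Theorem~\ref{thm:transfer} below, and on no other
hardness result.

\begin{theorem}[Segments]
\label{thm:segments}
For every fixed \(C>1\) and \(\theta>0\), TSPN for line segments in the
plane is NP-hard to approximate within \(C\), even when every segment
has slope in \([-\theta,\theta]\).
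\end{theorem}

The hardness does not depend on the regions being thin.  It holds for
squares, for fat triangles, and for polygons arbitrarily close to a
disk.

\begin{theorem}[Polygons of a fixed shape]
\label{thm:polygons}
Let \(\Pi\) be a convex polygon with rational vertices.  For every fixed
\(C>1\), TSPN for similar copies of \(\Pi\) is NP-hard to approximate
within \(C\).
\end{theorem}

\begin{corollary}[Paths, trees, and disjoint segments]
\label{cor:variants}
Theorems~\ref{thm:segments} and~\ref{thm:polygons} remain true when a
shortest stabbing path or stabbing tree is sought.  TSPN for pairwise
disjoint segments in \(\R^3\) is NP-hard to approximate within any fixed
constant.
\end{corollary}

\pp{Proof overview.}
We build a terrain of bounded length by superposing shallow V-shaped
pits at many scales.  As in Jones's traveling salesman
theorem~\cite{Jones90}, small bends accumulate only quadratically.  Each
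segment joins two points just above the opposite walls of a pit.  The
intended tours follow the terrain and visit some vertical spikes standing
on it.  If a segment leaves the terrain at angle \(\sigma\), a spike of
height \(y\) stabs it from within distance about \(y/\sigma\) of either
end.  We use \(K\) different angles, and one spike can serve all of
them.  The angles play a role similar to that of the aspect ratios in the
\(\eps\)-net lower bounds of Pach and Tardos~\cite{PT13}.

The binary expansion of an endpoint's abscissa has a sparse set of
\emph{public} bits, which name vertices of a digraph \(G\).  Its other
bits are \emph{private}.  Two endpoints are joined when each carries a
copy of part of the other's public data.  In this copy some vertices are
replaced by out-neighbors, as dictated by the other endpoint's private
bits.

In the NO case, every dense vertex set of \(G\) spans an arc.  We show
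that a tour much shorter than \(\log K\) leaves, for some angle and most
values of the public bits, at least one endpoint unserved.  The arcs of
\(G\) then produce a segment between two unserved endpoints.

In the YES case, \(G\) has a labeling that increases by one along arcs,
apart from a few vertices.  It lets each endpoint read off which of
about \(\log K\) candidate spikes lie within reach of its partner.  The
two ends can then play a hat-guessing game with \(q\) colors.  A
candidate is built when a guess is correct, so only a \(1/q\) fraction
is built, yet one of the two ends always guesses correctly.  Adding the
guesses modulo \(q\) lets the games for all \(K\) angles use the same
spikes.  The gap is \(\Omega(q)\).

\pp{Organization.}
Section~\ref{sec:preliminaries} fixes notation and gives the guessing
strategy.  Section~\ref{sec:digraphs} derives the hard digraphs, and
Section~\ref{sec:realization} turns them into segments.
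Section~\ref{sec:hardness} proves Theorem~\ref{thm:segments}, and
Section~\ref{sec:extensions} proves the remaining results.

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Strings, intervals, and curves}

Write \([N]=\{1,\ldots,N\}\) and \(x_+=\max\{x,0\}\).  The
\emph{density} of a subset of a finite set is its uniform measure.  A
\emph{dyadic interval of generation \(h\)} is an interval
\([z2^{-h},(z+1)2^{-h}]\) with \(z\in\Z\).  A binary string \(u\) of
length \(h\), read as the integer \(z\), determines such an interval
\(I_u\subseteq[0,1]\), whose midpoint we denote by \(\xi_u\).  The prefix
of length \(h\) of a string \(\omega\) is \(\omega|h\).  Curves are
continuous and rectifiable.  The \emph{width} \(\wid(e)\) of a segment
\(e\) is the length of its horizontal projection.

\subsection{Strict CSPs}

A \emph{binary strict CSP} has a finite alphabet \(\Sigma\) with
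nonnegative rational label costs, variables with nonnegative rational
weights of total one, and constraints.  Each constraint imposes a rule
\(\cR\subseteq\Sigma^2\) on an ordered pair of distinct variables.  The
optimum is the least weighted cost of an assignment obeying all
constraints.  A label \(\Top\) is \emph{absorbing} if every rule contains
all pairs in which \(\Top\) occurs.

A \emph{basic-LP solution} gives each variable a distribution on
\(\Sigma\) and each constraint a distribution on its rule, with matching
marginals.  Its value is the expected weighted cost.  It is
\emph{connected} if, in the support of each constraint's distribution,
any pair can be turned into any other by changing one coordinate at a
time without leaving the support.

\subsection{Hat guessing}

Two teams of \(R\) players wear hats with colors in \(\Z_q\).  Each player
sees only the opposite team and guesses the color of their own hat.
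Butler, Hajiaghayi, Kleinberg, and Leighton~\cite{BHKL08} showed that
large teams can ensure one correct guess.  We use their strategy in a
form that tolerates a common unknown offset added to all guesses.

\begin{lemma}[Guessing strategy]
\label{lem:hats}
For every \(q\ge2\) there are \(R\) and \(\Psi:\Z_q^R\to\Z_q^R\) such
that, for all \(x,y\in\Z_q^R\) and \(o\in\Z_q\), some \(r\in[R]\)
satisfies
\[
 x_r=\Psi(y)_r+o\qquad\text{or}\qquad y_r=\Psi(x)_r+o.
\]
\end{lemma}

\begin{proof}
We first construct a map \(\Phi\) for \(o=0\).  Index the coordinates by
\([q]\) together with all functions \(\varphi:\Z_q^q\to\Z_q\), and let
\(x^0\) be the part of \(x\) indexed by \([q]\).  Put
\(\Phi(y)_\varphi=\varphi(y^0)\) and
\[
 L(y)=\{a\in\Z_q^q:\varphi(a)\ne y_\varphi\text{ for every }\varphi\}.
\]
On any \(q\) distinct vectors, some \(\varphi\) takes all \(q\) values.
Hence \(|L(y)|<q\).  List \(L(y)\), and let \(\Phi(y)_l\) be the \(l\)th
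coordinate of its \(l\)th member, or zero if there is no such member.
If \(y_\varphi\ne\Phi(x)_\varphi\) for all \(\varphi\), then
\(x^0\in L(y)\), so \(x_l=\Phi(y)_l\) for some \(l\in[q]\).

For general offsets, use \(q\) disjoint copies of these coordinates,
indexed by \(o'\in\Z_q\).  On copy \(o'\), let \(\Psi\) apply \(\Phi\) and
subtract \(o'\) from every coordinate.  Copy \(o\) then contains the
required index.
\end{proof}

\section{Hard Digraphs from the Transfer Theorem}
\label{sec:digraphs}

We need the binary case of the connected-support transfer theorem
in~\cite[Theorem~9]{EGR26}, which is proved there from~\cite{KMTV11}
and~\cite{UGT}.

\begin{theorem}[Transfer]
\label{thm:transfer}
Fix a binary strict CSP with an absorbing label and optimum \(\kappa\).
Suppose it has a connected rational basic-LP solution of value \(\ell\),
and let \(0<\delta<(\kappa-\ell)/2\).  For binary strict CSPs with the
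same alphabet, costs, and rules, it is NP-hard to distinguish optimum at
most \(\ell+\delta\) from optimum at least \(\kappa-\delta\).
\end{theorem}

The next lemma is a cyclic version of the theorem of Bansal and
Khot~\cite{BK09} on almost bipartite graphs; Svensson~\cite{Svensson13}
uses similar digraphs.

\begin{lemma}[Hard digraphs]
\label{lem:digraphs}
For every fixed \(m\ge2\) and \(\eta>0\), it is NP-hard to distinguish
the following cases for a digraph \(G\) whose vertex set \(V\) has size a
power of two.
\begin{description}
\item[YES.] There are \(\chi:V\to\Z_m\) and a set \(Z\subseteq V\) of
density at most \(\eta\) such that \(\chi(y)=\chi(x)+1\) for every arc
\((x,y)\) with \(x,y\notin Z\).
\item[NO.] Every independent set has density at most \(\eta\).
\end{description}
\end{lemma}

\begin{proof}
Choose a rational \(0<\delta\le\min\{\eta/3,1/8\}\) and an integer
\(T\ge2/\delta\).  Take \(T\) variables of equal weight over
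\(\Z_m\cup\{\Top\}\), where \(\Top\) costs one and the other labels cost
zero.  On every pair of variables, in increasing order, impose the rule
consisting of the pairs \((a,a+1)\) and all pairs containing \(\Top\).
Three variables cannot all avoid \(\Top\), so \(\kappa\ge1-\delta\).

For each constraint, sample \((a,a+1)\) with \(a\) uniform, and replace
each coordinate independently by \(\Top\) with probability \(\delta\).
All marginals agree, and every supported pair reaches \((\Top,\Top)\) in
at most two steps.  This solution has value \(\delta\).  By
Theorem~\ref{thm:transfer}, it is NP-hard to distinguish optimum at most
\(2\delta\) from optimum at least \(1-2\delta\).

View the constraints of such an instance as arcs.  In the first case,
the variables labeled \(\Top\) by an optimal assignment have weight at
most \(2\delta\).  In the second, every independent set has weight at
most \(2\delta\), since we may label it by \(0\) and everything else by
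\(\Top\).  Let \(2^\nu\) be the least power of two that is at least
\(1/\delta\) times the number of variables.  Replace each variable of
weight \(w\) by \(\lfloor2^\nu w\rfloor\) or \(\lceil2^\nu w\rceil\)
clones, with \(2^\nu\) clones in all, and replace each arc by all arcs
between the corresponding clones.  The clones of any set of variables
have density at most its weight plus \(\delta\).  This gives both cases,
with \(Z\) the set of clones of variables labeled \(\Top\).
\end{proof}

We use the NO property in several coordinates at once.  A
\emph{forward move} replaces a vertex by an out-neighbor, and a
\emph{backward move} replaces it by an in-neighbor.

\begin{lemma}[Moves inside a dense set]
\label{lem:moves}
Let \(G\) be a NO instance and \(X\) a finite set.  Prescribe a direction
for each of \(s\) coordinates.  If \(Y\subseteq V^s\times X\) has density
greater than \(s\eta\), then some element of \(Y\) is obtained from an
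element of \(Y\) by making one move in the prescribed direction in each
of the \(s\) coordinates and keeping the \(X\)-coordinate.
\end{lemma}

\begin{proof}
Put \(Y_0=Y\).  Let \(Y_j\) consist of the points obtained from
\(Y_{j-1}\) by a move in coordinate \(j\), in its prescribed direction.
Once all other coordinates are fixed, \(Y_{j-1}\setminus Y_j\) is an
independent set of \(G\).  It therefore has density at most \(\eta\).
Thus \(Y\setminus Y_s\) has density at most \(s\eta\), and
\(Y\cap Y_s\ne\varnothing\).
\end{proof}

\section{Geometric Realization}
\label{sec:realization}

Fix a power of two \(q\ge2\), take \(R,\Psi\) from Lemma~\ref{lem:hats},
and fix an integer \(k\ge\max\{R,10^7\}\).  Define \(K,M,P,m\) and, for
\(0\le i\le K\), the numbers \(A_i,\sigma_i\) by
\[
 K=2^k,\qquad M=2^{11}K^2,\qquad m=2^P=M^K,\qquad
 A_i=M^{K-i},\qquad \sigma_i=\frac1{16A_i}.
\]
Note that \(97A_i\le2^P\) for \(i\ge1\).  Let \(G\) be a digraph with
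\(2^\nu\) vertices.

\subsection{Blocks and partners}

We divide the positions of a binary string into public and private ones.
A value (a bit, an element of \(\Z_q\), or a vertex of \(G\)) is written
\emph{publicly} by listing its bits, each followed by \(P\) filler
positions.  The bits of these values are \emph{public}.  All other
positions, including fillers, are \emph{private}.  Every position may
hold either bit.  By construction,
\begin{equation}
 \text{any \(P\) consecutive positions include at most one public position.}
\label{eq:sparse}
\end{equation}

A \emph{trial} consists of a publicly written \emph{group}
\((c;x_1,\ldots,x_P)\in\Z_q\times V^P\), followed by \(P\) consecutive
private bits \(d_1,\ldots,d_P\), called its \emph{digits}.  Digit \(d_l\)
is \emph{attached} to the entry \(x_l\).

A \emph{block of rank \(0\)} is a sequence of \(16k\) trials.  For
\(i\in[K]\), a \emph{block of rank \(i\)} has the layout
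\[
 \boxed{2P\text{ fillers}}\
 \boxed{\text{side bit }\eps}\
 \boxed{\text{header }\beta}\
 \boxed{B_1}\cdots\boxed{B_M}\
 \boxed{P\text{ fillers}},
\]
where the \emph{children} \(B_1,\ldots,B_M\) are blocks of rank \(i-1\).
The list \(\alpha\) of all public values in the children is the
\emph{body}.  The header is a list with exactly the same format as the
body.  The side bit and the header are written publicly.  A header
contains groups but no digits, so its groups are not trials.

The whole string is one block of rank \(K\), the \emph{root}.  Let \(N\)
be its length and \(D\) its number of vertex entries.  The number \(D\)
depends only on \(k\), and \(N=O_{q,k}(\nu+1)\).  We apply
Lemma~\ref{lem:digraphs} with the above \(m\) and with
\[
 \eta=\frac{4^{-D}}{2KD}.
\]
From now on, a block is a range of positions in the root.  There are
\(A_i\) blocks of rank \(i\).  Block \(B\) occupies positions
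\(\st(B)+1,\ldots,\en(B)\).

For a block \(B\) of positive rank, put
\[
 a_B=\st(B)+2P,\qquad b_B=\en(B)-P,\qquad w_B=2^{-a_B}.
\]
Thus the side bit is in position \(a_B+1\), and the last child ends in
position \(b_B\).  A \emph{leaf} of \(B\) is a string \(u\) of length
\(b_B\).  It specifies a header \(\beta_u\), a body \(\alpha_u\), and the
vector \(\mathbf d_u\) of all digits in \(B\).  It is a \emph{left leaf}
if positions \(a_B+1,a_B+2\) read \(00\), and a \emph{right leaf} if they
read \(11\).

Write \(\alpha\to_{\mathbf d}\beta\) if \(\beta\) is obtained from
\(\alpha\) by one forward move in every entry whose attached digit in
\(\mathbf d\) is \(1\), all other entries being copied.  A left leaf \(u\)
and a right leaf \(v\) of \(B\) are \emph{partners} if
\begin{equation}
 u|a_B=v|a_B,\qquad
 \alpha_u\to_{\mathbf d_u}\beta_v,\qquad
 \alpha_v\to_{\mathbf d_v}\beta_u.
\label{eq:partners}
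\end{equation}

\subsection{The terrain}

The numbers \(a_B\) are distinct.  Process the blocks of positive rank in
increasing order of \(a_B\), defining a function \(f_B:\R\to\R\) that
vanishes outside \([0,1]\) for each.  Let \(B\) have rank \(i\), and let
\(J\subseteq[0,1]\) be a dyadic interval of generation \(a_B\).  The sum
of the earlier functions is linear on \(J\).  If its slope has absolute
value at most \(1/8\), we say that \(J\) \emph{has a pit} and set
\[
 f_B(\xi)=-\sigma_i\operatorname{dist}(\xi,\partial J)\qquad(\xi\in J).
\]
Otherwise \(f_B=0\) on \(J\).  Since \(\sigma_i\le1/16\), the function
\(f=\sum_Bf_B\) is \(3/16\)-Lipschitz.  Its graph over \([0,1]\) is the
\emph{terrain}.  The \emph{height} of a point \(p=(\xi,y)\) is
\(\hgt(p)=y-f(\xi)\).  A \emph{spike} is a vertical segment whose lower
end lies on the terrain.

Let \(g_B\) be the sum of \(f_{B'}\) over the blocks \(B'\) of positive
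rank strictly inside \(B\).  A leaf \(u\) of \(B\) is \emph{regular} if
\(J=I_{u|a_B}\) has a pit and
\begin{equation}
 |g_B(\xi)-g_B(\xi_u)|\le\frac{\sigma_i}8|\xi-\xi_u|\qquad(\xi\in J).
\label{eq:regular}
\end{equation}

\begin{lemma}
\label{lem:regular}
In every block of positive rank, the irregular leaves have density at
most \(1/K\).
\end{lemma}

\begin{proof}
Each derivative \(f_B'\) has mean zero on every dyadic interval of
generation \(a_B\), and the earlier derivatives are constant there.  The
derivatives are therefore orthogonal in \(L^2[0,1]\).  A block \(B\) of
rank \(i\) contains \(M^l\) blocks of rank \(i-l\), so
\begin{equation}
 \|g_B'\|_1\le\|g_B'\|_2
 \le\Bigl(\sum_{l\ge1}M^l(\sigma_iM^{-l})^2\Bigr)^{1/2}
 =\frac{\sigma_i}{\sqrt{M-1}}.
\label{eq:drift}
\end{equation}
If an interval has no pit, no later pit is placed inside it.  On that
interval \(|f'|>1/8\), and hence \(|g_{\rm root}'|>1/16=\sigma_K\).  By
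\eqref{eq:drift} for the root, such intervals cover measure at most
\(1/\sqrt{M-1}\).

Suppose next that \eqref{eq:regular} fails at \(\xi\).  Let \(L\) be the
smallest interval containing \(I_u\) and \(\xi\).  The average of
\(|g_B'|\) over \(L\) exceeds \(\sigma_i/16\).  For \(\xi\in I_u\) this
holds because \(g_B'\) is constant on \(I_u\), and otherwise because
\(|L|\le2|\xi-\xi_u|\).  Choose one such \(L\) for each failing leaf.  A
minimal subfamily with the same union covers each point at most twice.
The union thus has measure at most
\(32\|g_B'\|_1/\sigma_i\le32/\sqrt{M-1}\).  Finally,
\(33/\sqrt{M-1}\le1/K\).
\end{proof}

\subsection{The segments}

For a block \(B\) of rank \(i\ge1\), put \(\delta_B=\sigma_i2^{-b_B}\).
Represent each leaf \(u\) by the point
\(p_u=(\xi_u,f(\xi_u)+\delta_B)\).  The family \(S\) consists of the
segments \(p_up_v\), over all blocks of positive rank and all pairs
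\(u,v\) of regular partners; see Figure~\ref{fig:pit}.  Their slopes lie
in \([-3/16,3/16]\).  Since \(2^N\) is polynomial in \(|V|\) and
\eqref{eq:regular} need only be tested at breakpoints, \(f\) and \(S\) are
computable in polynomial time.  All coordinates are dyadic rationals
with \(O(N)\) bits.

\begin{figure}[t]
\centering
\begin{tikzpicture}[font=\small]
 \draw[thick] (0,0)--(1.25,-.42)--(2.5,-.7)--(3.75,-1.12)--(5,-1.4)
   --(6.25,-1.12)--(7.5,-.7)--(8.75,-.42)--(10,0);
 \draw[blue!70!black,thick] (.9,-.2)--(8.2,-.44);
 \fill (.9,-.2) circle (1.3pt) node[above] {\(p_u\)};
 \fill (8.2,-.44) circle (1.3pt) node[above] {\(p_v\)};
 \draw[orange!90!black,very thick] (2,-.588)--(2,.05)
   node[above,black] {spike};
 \draw[|-|] (0,-1.75)--(10,-1.75) node[midway,below] {\(J\)};
\end{tikzpicture}
\caption{A pit, the segment joining two partners, and a spike stabbing it
near its left end.  Slopes are exaggerated.  Each wall carries smaller
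pits with their own segments.}
\label{fig:pit}
\end{figure}

Our lower bound will hold even if each segment \(e\) is enlarged to its
\emph{cap}
\[
 \capof(e)=e+\{(s_1,s_2):|s_1|\le s_2\le K\wid(e)\}.
\]

\begin{lemma}[Height profile]
\label{lem:profile}
Let \(e=p_up_v\in S\) come from a block \(B\) of rank \(i\).
\begin{enumerate}
\item[(a)] If \(p\in e\) has abscissa \(\xi\) and
\(\zeta=\min\{\xi-\xi_u,\xi_v-\xi\}\), then
\[
 \tfrac13(\delta_B+\sigma_i\zeta)\le\hgt(p)\le2(\delta_B+\sigma_i\zeta).
\]
\item[(b)] If \(p\in\capof(e)\) has abscissa \(\xi\), then
\(\delta_B/3\le\hgt(p)\le2^Pw_B\).  Moreover, all of \(I_u\) or all of
\(I_v\) lies within distance \(3\hgt(p)/\sigma_i\) of \(\xi\).
\end{enumerate}
\end{lemma}

\begin{proof}
For a function \(\phi\), let its \emph{defect} be the value at \(\xi\) of
its linear interpolant between \(\xi_u\) and \(\xi_v\), minus
\(\phi(\xi)\).  In (a), \(\hgt(p)\) is \(\delta_B\) plus the defect of
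\(f\).  We split \(f\) into four parts on \(J=I_{u|a_B}\).

The functions preceding \(f_B\) are linear on \(J\) and have defect zero.
For \(f_B\), let \(r,r'\in[w_B/4,w_B/2]\) be the distances from
\(\xi_u,\xi_v\) to the midpoint of \(J\).  Its defect is
\[
 \frac{2\sigma_i}{r+r'}\min\{r'(\xi-\xi_u),\,r(\xi_v-\xi)\}
 \in[\tfrac23\sigma_i\zeta,\tfrac43\sigma_i\zeta].
\]
By \eqref{eq:regular}, the interpolant of \(g_B\) has slope at most
\(\sigma_i/8\) in absolute value.  Applying \eqref{eq:regular} again at
the nearer end bounds the absolute defect of \(g_B\) by
\(\sigma_i\zeta/4\).  Every remaining block \(B'\) has
\(a_{B'}\ge b_B+P\).  The sum of their functions is nonpositive and at
least \(-2^{-b_B-P}/16\ge-\delta_B/2\), so its absolute defect is at most
\(\delta_B/2\).  Adding these bounds proves (a).

For (b), write \(p=p_0+(s_1,s_2)\) as in the definition of the cap, and
let \(\zeta\) refer to \(p_0\in e\).  The Lipschitz bound gives
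\(s_2/2\le\hgt(p)-\hgt(p_0)\le2s_2\).  Hence
\(\delta_B/3\le\hgt(p)\le w_B+2Kw_B\le2^Pw_B\).  Every point of the leaf
interval at the end nearer to \(p_0\) is at distance at most
\[
 2^{-b_B}+\zeta+s_2\le3\hgt(p_0)/\sigma_i+s_2\le3\hgt(p)/\sigma_i
\]
from \(\xi\).
\end{proof}

\section{Hardness for Segments}
\label{sec:hardness}

\begin{theorem}[Segment gap]
\label{thm:gap}
If \(G\) is a YES instance, there are spikes of total length at most
\(1+48k/q\) that together stab every segment of \(S\).  If \(G\) is a NO
instance, every curve meeting \(\capof(e)\) for all \(e\in S\) has length
greater than \(10^{-7}k\).
\end{theorem}

\subsection{Completeness}

Let \(\chi\) and \(Z\) witness the YES case.

\pp{Views.}
The \emph{view} of a string keeps all side bits, including their copies
in headers, and replaces each group \((c;x_1,\ldots,x_P)\) by the pair
\((c,\tau)\in\Z_q\times\Z_m\), where
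\begin{equation}
 \tau=\sum_{l=1}^P2^{P-l}\bigl(\chi(x_l)+d_l\bigr)\bmod m.
\label{eq:view}
\end{equation}
Here \(d_1,\ldots,d_P\) are the digits if the group belongs to a trial,
and are zero if it belongs to a header.  We write \((c_t,\tau_t)\) for the
view of trial \(t\), and \((\eps,\bar\beta,\bar\alpha)\) for the view of a
block of positive rank.  A forward move outside \(Z\) increases \(\chi\)
by one.  Therefore, if \(u,v\) are partners whose headers and bodies
contain no vertex of \(Z\), then \eqref{eq:partners} gives
\begin{equation}
 \bar\beta_u=\bar\alpha_v,\qquad \bar\beta_v=\bar\alpha_u.
\label{eq:exchange}
\end{equation}

\pp{Hats and guesses.}
By induction on \(i\), we define a \emph{residue} \(\res_i(t)\in\Z_q\) for
each trial \(t\), as a function of the view of the rank-\(i\) block
containing \(t\).  Set \(\res_0(t)=c_t\).

Let \(i\ge1\) and \(\eps\in\{0,1\}\), and let \(\bar\alpha\) be any list
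with the format of the view of a rank-\(i\) body.  Call a trial \(t\)
\emph{active} for \((i,\eps)\) if, modulo \(m\),
\[
 \tau_t\in
 \begin{cases}
  \{-A_i,\ldots,-1\}&\text{when }\eps=0,\\
  \{0,\ldots,A_i-1\}&\text{when }\eps=1.
 \end{cases}
\]
Call a child active if it contains an active trial.  The \emph{hat
vector} \(H_{i,\eps}(\bar\alpha)\in\Z_q^R\) has as its \(r\)th entry the
value \(\res_{i-1}(t)\), where \(t\) is the first active trial of the
\(r\)th active child.  The entry is zero if there are fewer than \(r\)
active children.  A header has the format of a body, so we may also apply
this function to \(\bar\beta\), reading it as a body.

Now consider a rank-\(i\) block with view \((\eps,\bar\beta,\bar\alpha)\).
Suppose that exactly \(r-1\) of the children before \(B_j\) are active
for \((i,\eps)\).  The block's \emph{guess} for \(B_j\) is
\[
 \Gamma_j=\Psi\bigl(H_{i,1-\eps}(\bar\beta)\bigr)_r
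\]
if \(r\le R\), and zero otherwise.  For every trial \(t\) in \(B_j\), set
\(\res_i(t)=\res_{i-1}(t)-\Gamma_j\).  This completes the induction.

The guess for a child depends only on bits preceding that child.
Consequently \(\res_K(t)\) equals \(c_t\) minus a function of the bits
preceding trial \(t\).

\pp{The spikes.}
Let trial \(t\) end in position \(h\).  A string \(\pi\) of length \(h-P\)
determines the group of \(t\) and the value \(\res_K(t)\), and this value
is zero for exactly a \(1/q\) fraction of the strings.  For each such
\(\pi\), build a spike of length \(2^{-h}\) at every abscissa in \([0,1]\)
of the form
\begin{equation}
 \min I_\pi+z2^{-h},\qquad z\in\Z,\quad -m<z<2m,\quad
 z+\sum_{l=1}^P2^{P-l}\chi(x_l)\equiv0\pmod m.
\label{eq:spikes}
\end{equation}
There are at most three values of \(z\), so one trial contributes length
at most \(3\cdot2^{-P}/q\).  The root has \(16kM^K=16k2^P\) trials.  These
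spikes therefore have total length at most \(48k/q\).

Call a leaf of a rank-\(i\) block \(B\), with side bit \(\eps\),
\emph{exceptional} if its header or body contains a vertex of \(Z\), or if
fewer than \(R\) children are active for \((i,\eps)\).  For every
exceptional leaf \(u\), build also the spike of length \(\delta_B\) ending
at \(p_u\).

A uniform leaf has a vertex of \(Z\) in its header or body with
probability at most \(D\eta\).  Given the public bits, the values
\(\tau_t\) are independent and uniform.  Each child has \(16kM^{i-1}\)
trials, each active with probability \(A_i/m=M^{-i}\).  The children are
thus independently active with probability at least
\(1-\exp(-16k/M)\ge8k/M\).  Since \(R\le4k\), the Chernoff bound shows
that fewer than \(R\) are active with probability at most \(\exp(-k)\).
The exceptional spikes have total length at most
\[
 \sum_{i=1}^KA_i\sigma_i\bigl(\exp(-k)+D\eta\bigr)
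 =\frac K{16}\bigl(\exp(-k)+D\eta\bigr)\le1.
\]

\pp{Feasibility.}
Let \(p_up_v\in S\) come from a block \(B\) of rank \(i\), with \(u\) the
left leaf.  We may assume that neither leaf is exceptional.  Put
\(x=H_{i,0}(\bar\alpha_u)\) and \(y=H_{i,1}(\bar\alpha_v)\).  Each block
strictly containing \(B\) makes a guess for its child containing \(B\).
Let \(o\) be the sum of these guesses.  It depends only on bits preceding
\(B\), so it is the same for \(u\) and \(v\).

Let \(r\in[R]\).  By \eqref{eq:exchange}, the first active trial of the
\(r\)th active child has final residue \(\res_K\) equal to
\[
 x_r-\Psi(y)_r-o\quad\text{in }u,\qquad\qquad
 y_r-\Psi(x)_r-o\quad\text{in }v.
\]
By Lemma~\ref{lem:hats}, one of the two leaves has an active trial \(t\)
with \(\res_K(t)=0\).  Let \(t\) end in position \(h\), let \(\pi\) be the
prefix of that leaf of length \(h-P\), and put \(d=\sum_l2^{P-l}d_l\) for
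the digits of \(t\).  The midpoint of the leaf interval lies strictly
between \(\min I_\pi+d2^{-h}\) and \(\min I_\pi+(d+1)2^{-h}\).

If the leaf is \(u\), activity and \eqref{eq:view} show that
\eqref{eq:spikes} has a solution \(z\in\{d+1,\ldots,d+A_i\}\).  If it is
\(v\), there is a solution \(z\in\{d-A_i+1,\ldots,d\}\).  In either case
the abscissa in \eqref{eq:spikes} is within \(A_i2^{-h}\) of that end of
the segment, in the direction of the other end.  Since
\(A_i2^{-h}\le2^{P-h}\le w_B/4\), it lies between \(\xi_u\) and \(\xi_v\).
By Lemma~\ref{lem:profile}(a) and \(h\le b_B\), the height of the segment
there is positive and at most
\(2(\delta_B+\sigma_iA_i2^{-h})\le2^{-h}\).  The spike stabs the segment.
This proves the first assertion of Theorem~\ref{thm:gap}.

\subsection{Shadows of a curve}

Fix a curve \(\gamma\) of length at most \(10^{-7}k\).  We first replace it
by a family of dyadic intervals.  This is the quadtree charging used
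in~\cite{Mitchell10,DTdisks}, applied after flattening the terrain.

For \(0\le h\le N\), \emph{mark} a dyadic interval \(I\subset\R\) of
generation \(h\) if \(\gamma\) has a point with abscissa in \(I\) and
height in \([2^{-h},2^{1-h}]\).  Let \(W\) be the total length of all
marked intervals.

\begin{lemma}
\label{lem:marked}
We have \(W\le32\cdot10^{-7}k\).
\end{lemma}

\begin{proof}
The image \(\gamma'\) of \(\gamma\) under
\((\xi,y)\mapsto(\xi,y-f(\xi))\) is at most \(5/4\) times as long as
\(\gamma\).  It meets the square \(I\times[|I|,2|I|]\) for every marked
\(I\).  Enlarge this square by \(|I|/2\) on all four sides.  A point lies
in enlarged squares of at most three generations, and in at most three
of each generation.  If \(\gamma'\) is not contained in the enlarged
square of \(I\), it travels at least \(|I|/2\) inside it.  At most nine
enlarged squares contain all of \(\gamma'\).  Hence
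\(W\le18\cdot\frac54\cdot10^{-7}k+9\), and \(k\ge10^7\).
\end{proof}

From now on, \(\omega\) is uniform in \(\{0,1\}^N\).  For \(i\in[K]\) and
\(P\le h\le N\), the \emph{shadow} \(E_{h,i}\) is the event that
\(I_{\omega|h}\) is at distance at most \(96A_i2^{-h}\) from a marked
interval of generation \(h\).  It depends only on \(\omega|h\).  For a
block \(B\), put
\[
 T_B=\{h:\st(B)+P\le h\le\en(B)\}.
\]
If \(B\) has rank \(i\ge1\), call \(\omega\) \emph{free for \(B\)} if the
leaf \(\omega|b_B\) is regular and \(\omega\notin E_{h,i}\) for all
\(h\in T_B\).

\begin{lemma}
\label{lem:missed}
If two partners \(u,v\) in \(B\) both extend to strings that are free for
\(B\), then \(p_up_v\in S\) and \(\gamma\) misses its cap.
\end{lemma}

\begin{proof}
Both leaves are regular, so the segment belongs to \(S\).  Suppose that a
point \(p\) of its cap lies on \(\gamma\), and choose \(h\) with
\(2^{-h}\le\hgt(p)<2^{1-h}\).  Lemma~\ref{lem:profile}(b) gives
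\(h\ge a_B-P\) and \(2^h<96A_i2^{b_B}\le2^{b_B+P}\).  Thus \(h\in T_B\).
The abscissa of \(p\) lies in a marked interval of generation \(h\), and
all of \(I_u\) or \(I_v\) is within \(3\hgt(p)/\sigma_i<96A_i2^{-h}\) of
it.  Every extension of that leaf therefore lies in \(E_{h,i}\), a
contradiction.
\end{proof}

We next bound the shadows of all ranks by a single quantity.  Let
\(n_h(\omega)\) count the marked intervals of generation \(h\) contained
in \(I_{\omega|(h-P)}\) or in one of its two neighbors of the same
generation.  Put \(\lambda_h=400\cdot2^{-P}n_h\).  Each marked interval is
counted for at most three prefixes, so Lemma~\ref{lem:marked} gives
\begin{equation}
 \sum_{h=P}^N\E\lambda_h\le1200\,W\le k/128.
\label{eq:total-load}
\end{equation}
Fix \(\omega|(h-P)\) and \emph{all} public bits of \(\omega\).  Since
\(96A_i+1\le2^P\), only the \(n_h\) counted intervals can cause
\(E_{h,i}\).  Each does so for at most \(192A_i+3\) values of
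\(\omega|h\).  By \eqref{eq:sparse}, each value has conditional
probability at most \(2^{1-P}\).  Hence
\begin{equation}
 \Prb\bigl[E_{h,i}\bigm|\omega|(h-P),\text{ all public bits}\bigr]
 \le A_i\lambda_h.
\label{eq:shadow}
\end{equation}
This is the reason for spreading out the public bits: revealing all of
them at most doubles the bound on a shadow.

\subsection{A block with many free strings}

Let \(\cF_B\) be the \(\sigma\)-algebra generated by \(\omega|\st(B)\)
and all public bits.  For a block \(B\) with children
\(B_1,\ldots,B_M\), call \(\omega\) \emph{dead for \(B\)} if its atom of
\(\cF_{B_1}\) contains no string that is free for \(B\).

\begin{lemma}
\label{lem:alive}
For some block \(B\) of positive rank,
\(\Prb[\omega\text{ is dead for }B]\le1/16\).
\end{lemma}

\begin{proof}
We show that the shadows in a block can exhaust many atoms only by
concentrating on particular children, and that this cannot happen at
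every rank.

Define the \emph{load} of a block \(B\) of rank \(i\ge0\) as
\[
 \rho_B=A_i\sum_{h\in T_B}\E[\lambda_h\mid\cF_B].
\]
For \(i\ge1\), the sets \(T_{B_j}\) are disjoint subsets of \(T_B\).  Let
\(\ell_B\ge0\) be the contribution to \(\rho_B\) of the indices in
\(T_B^*=T_B\setminus\bigcup_jT_{B_j}\).  Since \(A_{i-1}=MA_i\),
\begin{equation}
 \rho_B=\ell_B+\frac1M\sum_{j=1}^M\E[\rho_{B_j}\mid\cF_B].
\label{eq:load}
\end{equation}
There are \(A_i\) blocks of rank \(i\), with disjoint sets \(T_B\).  By
\eqref{eq:total-load}, the average of \(\E\rho_B\) over them is at most
\(k/128\).

Put \(\Lambda=k/4\) and, for blocks of positive rank,
\[
 \Delta_B=\min\{\rho_B,\Lambda\}
  -\frac1M\sum_{j=1}^M\E\bigl[\min\{\rho_{B_j},\Lambda\}\mid\cF_B\bigr].
\]
By \eqref{eq:load}, \(\Delta_B\ge0\).  On the event
\(U_B=\{\rho_B\le\Lambda\}\in\cF_B\), we have
\begin{equation}
 \Delta_B=\ell_B+\frac1M\sum_{j=1}^M
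   \E\bigl[(\rho_{B_j}-\Lambda)_+\mid\cF_B\bigr].
\label{eq:excess}
\end{equation}
Let \(\phi_i\in[0,\Lambda]\) be the average of
\(\E\min\{\rho_B,\Lambda\}\) over blocks of rank \(i\).  The average of
\(\E\Delta_B\) over these blocks is \(\phi_i-\phi_{i-1}\).  Fix a rank
\(i\in[K]\) at which this difference is at most \(\Lambda/K\).

Consider a block \(B\) of this rank.  Let
\(E_j=\bigcup_{h\in T_{B_j}}E_{h,i}\).  This event depends only on
\(\omega|\en(B_j)\).  Because \(\st(B_j)\le h-P\) for \(h\in T_{B_j}\),
inequality \eqref{eq:shadow} gives
\(\Prb[E_j\mid\cF_{B_j}]\le\rho_{B_j}/M\).  Let \(X_0\) be the event that
\(U_B\) holds and \(\omega\) is dead for \(B\), and put
\(X_j=X_{j-1}\setminus E_j\).  Then \(X_{j-1}\in\cF_{B_j}\), so
\[
 \Prb[X_j]\ge\Bigl(1-\frac\Lambda M\Bigr)\Prb[X_{j-1}]
   -\frac1M\E\bigl[\one_{U_B}(\rho_{B_j}-\Lambda)_+\bigr].
\]
No string in \(X_M\) is free.  Each therefore has an irregular leaf or
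lies in \(E_{h,i}\) for some \(h\in T_B^*\).  Lemma~\ref{lem:regular} and
\eqref{eq:shadow} give
\[
 \Prb[X_M]\le1/K+\E[\one_{U_B}\ell_B].
\]
Since \(\Lambda\le M/2\), we have \((1-\Lambda/M)^M\ge4^{-\Lambda}\).
Iterating the recurrence and using \eqref{eq:excess}, we obtain
\(4^{-\Lambda}\Prb[X_0]\le1/K+\E\Delta_B\).  Markov's inequality bounds
the probability that \(U_B\) fails, so
\[
 \Prb[\omega\text{ is dead for }B]
 \le\frac{\E\rho_B}\Lambda+4^\Lambda\Bigl(\frac1K+\E\Delta_B\Bigr).
\]
The average of the right side over blocks of rank \(i\) is at most
\(1/32+2^{-k/2}(1+k/4)\le1/16\).
\end{proof}

\subsection{Soundness}

Suppose that \(G\) is a NO instance.  Take \(B\) from
Lemma~\ref{lem:alive}, and fix a prefix \(\pi\) of length \(a_B\) given
which \(\omega\) is dead with probability at most \(1/16\).  For a digit
vector \(\mathbf d\), let \(\cL_{\mathbf d}\) be the set of pairs
\((\beta,\alpha)\) such that some left leaf with prefix \(\pi\), header
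\(\beta\), body \(\alpha\), and digits \(\mathbf d\) extends to a free
string.  Define \(\cR_{\mathbf d}\) in the same way for right leaves.

If \((\beta,\alpha)\) lies in no \(\cL_{\mathbf d}\), then every string
that begins with \(\pi00\) and has this header and body is dead.  The
same holds for the sets \(\cR_{\mathbf d}\) and the prefix \(\pi11\).
Given \(\pi\), each of these two prefixes has probability \(1/4\).  Thus
the complements of \(\bigcup_{\mathbf d}\cL_{\mathbf d}\) and
\(\bigcup_{\mathbf d}\cR_{\mathbf d}\) have densities summing to at most
\(1/4\).  Exchanging header and body preserves density, and \(B\) has at
most \(D\) digits.  Hence there are \(\mathbf d,\mathbf d'\) for which
\[
 Y=\{(\beta,\alpha):(\beta,\alpha)\in\cL_{\mathbf d},\
                    (\alpha,\beta)\in\cR_{\mathbf d'}\}
\]
has density at least \(\frac34\cdot4^{-D}>D\eta\).

Apply Lemma~\ref{lem:moves} to \(Y\).  Prescribe forward moves in the
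entries of \(\alpha\) selected by the ones of \(\mathbf d\), and backward
moves in the entries of \(\beta\) selected by the ones of \(\mathbf d'\).
At most \(D\) entries move.  We obtain
\((\beta,\alpha),(\beta',\alpha')\in Y\) with
\[
 \alpha\to_{\mathbf d}\alpha',\qquad \beta'\to_{\mathbf d'}\beta.
\]
Let the left leaf \(u\) witness \((\beta,\alpha)\in\cL_{\mathbf d}\), and
let the right leaf \(v\) witness \((\alpha',\beta')\in\cR_{\mathbf d'}\).
Then \(v\) has header \(\alpha'\) and body \(\beta'\), so \(u,v\) satisfy
\eqref{eq:partners}.  By Lemma~\ref{lem:missed}, \(\gamma\) misses the cap
of a segment of \(S\).  This completes the proof of
Theorem~\ref{thm:gap}.

\begin{proof}[Proof of Theorem~\ref{thm:segments}]
We may assume that \(\theta\le1\) is rational.  Choose a power of two
\(q>2\cdot10^9C\), and then \(k\ge\max\{R,10^7,q/\theta\}\).  These choices
fix \(m\) and \(\eta\) before \(G\) is given.  Output the image of \(S\)
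under \(F(\xi,y)=(\xi,\theta y)\).  Its slopes lie in
\([-\theta,\theta]\).

In the YES case, the images of the terrain and the spikes form a
connected network of length at most \(2+\theta(1+48k/q)\).  Traversing it
twice gives a tour of length at most \(102\,\theta k/q\).  In the NO case,
every stabbing curve has length greater than \(10^{-7}\theta k\), because
\(F^{-1}\) increases lengths by a factor of at most \(1/\theta\).  The
ratio of the two bounds is \(q/(102\cdot10^7)>C\), and
Lemma~\ref{lem:digraphs} finishes the proof.
\end{proof}

\section{Extensions to Polygons, Paths, and Trees}
\label{sec:extensions}

The two bounds just proved apply to any family of regions lying between
the segments \(F(e)\) and the sets \(F(\capof(e))\).

\begin{proof}[Proof of Theorem~\ref{thm:polygons}]
Fix an edge \(e_0\) of \(\Pi\), and choose coordinates in which it is
horizontal, has unit length, and has \(\Pi\) above it.  By convexity,
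there is an integer \(b\ge1\) such that every point of \(\Pi\) has the
form \(p_0+(s_1,s_2)\) with \(p_0\in e_0\), \(|s_1|\le bs_2\), and
\(s_2\le b\).  Run the preceding reduction with \(\theta=1/(4b)\), taking
\(k\) large enough that \(K\ge5b^2\).

For \(e\in S\), place a similar copy of \(\Pi\) above \(F(e)\), with
\(e_0\) mapped onto \(F(e)\).  Its vertices are rational.  If \(F(e)\) has
slope \(a\), then \(|a|\le\theta\), and the displacement \((s_1,s_2)\)
becomes \(\wid(e)\,(s_1-as_2,\ s_2+as_1)\).  After applying \(F^{-1}\),
its first coordinate has absolute value at most \(2bs_2\wid(e)\).  Its
second coordinate lies between \(3bs_2\wid(e)\) and
\(5bs_2\wid(e)\le K\wid(e)\).  Thus the copy contains \(F(e)\) and is
contained in \(F(\capof(e))\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:variants}]
The optimal lengths of a stabbing tree, path, and tour are within a
factor of two of one another, which gives the first assertion.  For the
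second, take \(\theta=1\) and lift the \(n\) segments to distinct
horizontal planes at heights in \([0,1/(2n)]\).  Vertical detours add at
most \(1\le k/q\) to the tour in the YES case.  Projection onto the
original plane preserves the lower bound in the NO case.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

Unless \(P=NP\), planar TSPN has no constant-factor approximation for
segments, or for similar copies of any one convex polygon.  Constant
description complexity, fatness, and nearly parallel orientation are
therefore not enough, even together, to extend the known algorithms for
disks, disjoint regions, and regions of comparable size.

For fixed \(C\), the number of blocks is constant and the segments of one
block have widths within a factor of two.  The hard instances thus use a
bounded number of length scales, although the ratio between the extreme
scales grows polynomially with the input.  Our reduction gives no
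explicit hardness factor as a function of \(n\), since the parameters of
the Unique Games theorem are fixed constants.  Determining that function
for segments is a natural next question.

\end{document}
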